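\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\title[Coarse Ricci curvature and volume doubling]{Coarse Ricci curvature at a single scale, the Bishop--Gromov inequality and the Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

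\begin{document}

\begin{abstract}
Let $M$ be a complete Riemannian manifold of bounded geometry, carrying a reversible random walk with regular steps of unit size. We prove that if the walk has nonnegative coarse Ricci curvature in the sense of Ollivier, then $M$ satisfies, at every scale:
\begin{itemize}
\item the volume doubling property;
\item the Poincar\'e inequality;
\item the parabolic Harnack inequality.
\end{itemize}
A lower curvature bound $-\kappa$ gives a Bishop--Gromov inequality with exponential rate of the optimal order $\sqrt\kappa$. This answers, for random walks on manifolds, Ollivier's question about a Bishop--Gromov theorem. The main tool is a measure contraction inequality, which comes from a quantity that is almost conserved along pairs of geodesics. The results apply as soon as the heat operator at one time, or the average over balls of one radius below the injectivity radius, does not increase Lipschitz constants.
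\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the global analysis on a complete $n$-dimensional manifold with $\Ric\ge-\kappa$ rests on the Bishop--Gromov inequality, in the form
\begin{equation}\label{BG}
\frac{\vol B(x,R)}{\vol B(x,r)}\le \Big(\frac Rr\Big)^n e^{\sqrt{(n-1)\kappa}\,R},\qquad 0<r\le R .
\end{equation}
For $\kappa=0$ this gives the \emph{volume doubling property}. Together with Buser's Poincar\'e inequality \cite{Bu}, doubling yields the parabolic Harnack inequality \cite{Gri}, \cite{SC} and the finite dimensionality of the spaces of harmonic functions of polynomial growth \cite{CM}.

Ollivier \cite{O1} introduced a notion of Ricci curvature that looks at a metric space only at the scale of one step of a random walk. Let $W_1$ denote the $L^1$ transportation distance.

\begin{definition}\label{D:curv}
A Markov kernel $P$ on a metric space $(M,d)$ has \emph{coarse Ricci curvature at least} $-\kappa$ if
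\begin{equation}\label{curv}
W_1\big(P(x,\cdot),P(y,\cdot)\big)\le(1+\kappa)\,d(x,y),\qquad x,y\in M .
\end{equation}
Equivalently, $\Lip(Pf)\le(1+\kappa)\Lip(f)$ for every Lipschitz function $f$.
\end{definition}

The model example is the walk on a Riemannian manifold that jumps to a uniform point of the ball $B(x,\rho)$. As $\rho\to0$ its coarse curvature, suitably rescaled, recovers the Ricci tensor. Similarly, $\Ric\ge0$ holds if and only if $e^{t\Delta}$ satisfies \eqref{curv} with $\kappa=0$ for \emph{every} $t>0$, see \cite{vRS}. At a single scale the condition is weaker, and it allows the Ricci tensor to have negative directions at every point (Remark \ref{R:ex}). In Problem L of \cite{O2}, Ollivier asked whether coarse Ricci curvature supports a Bishop--Gromov theorem. The difficulty is that \eqref{curv} contains no dimension parameter.

Work on this problem has concentrated on graphs of bounded degree and nonnegative curvature. Salez \cite{Sa} proved that they are not expanders. Brena, Hutchcroft and M\"unch \cite{BHM} proved polynomial growth in the transitive case, and Zhou \cite{Zhou} proved subexponential growth in general. Polynomial growth has now been established for all such graphs \cite{PG1}, \cite{PG2}; sharp exponents are studied in \cite{Zhao}. These are bounds on the volume of a ball rather than on a ratio of volumes. Bai and Cheng \cite{BC} obtained doubling for graphs with finitely many triangles. For a different condition, that of Bakry and \'Emery, doubling on graphs is proved in \cite{GHH}, \cite{DLZ}. For a walk of fixed step size on a manifold, to our knowledge not even polynomial growth was known. We prove the analogue of \eqref{BG} in this setting.

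Our framework is the following. Let $M$ be a complete connected Riemannian manifold of dimension $n$, with distance $d$ and a measure $\mu=e^W\vol$, where $W$ is smooth. Let
\[
Pf(x)=\int_M p(x,y)f(y)\,d\mu(y),\qquad p(x,y)=p(y,x)\ge0,\qquad P1=1 .
\]
We write $p_j$ for the kernel of $P^j$, $(X_t)_{t\in\mathbb N}$ for the random walk, and $V(x,r)=\mu(B(x,r))$. The following hypotheses, in which $A\ge1$ is a constant, play the role of bounded degree. They are in force throughout.
\begin{itemize}
\item[(H.1)] $\Ric\ge-A$, $\ \vol B(x,1)\ge1/A$ for all $x$, and $|W|+|\nabla W|+|\nabla^2W|\le A$.
\item[(H.2)] $p(\cdot,y)\in C^3(M)$, and $|\nabla_x^ip(x,y)|\le Ae^{-d(x,y)^2/A}$ for $0\le i\le3$.
\item[(H.3)] $p(x,y)\ge1/A$ whenever $d(x,y)\le1/A$.
\end{itemize}
For the Poincar\'e inequality only, we also use:
\begin{itemize}
\item[(H.4)] $|\nabla_xp(x,y)|\le A\,p_j(x,y)$ for all $x,y$, for some integer $1\le j\le A$.
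\end{itemize}
By themselves these hypotheses allow exponential volume growth. Our main result is the following.

\begin{theorem}\label{T:main}
Suppose that $P$ has coarse Ricci curvature at least $-\kappa$, where $0\le\kappa\le1$. There are constants $C,N$, depending only on $n$ and $A$, such that for all $x\in M$ and $0<r\le R$,
\begin{equation}\label{main}
\frac{V(x,R)}{V(x,r)}\le C\Big(\frac Rr\Big)^Ne^{C\sqrt\kappa\,R}.
\end{equation}
Moreover, $\E_x\,d(x,X_t)^2\le Ct$ whenever $\kappa t\le1$.
\end{theorem}

The heat kernel on a hyperbolic space of small curvature shows that the order $\sqrt\kappa$ cannot be improved. We make no claim of sharpness for $C$ and $N$. By Gromov's criterion, \eqref{main} also gives a compactness theorem. If a sequence $(M_i,P_i)$ satisfies (H.1)--(H.3) with the same $n$ and $A$, and has curvature at least $-\ve_i^2$ with $\ve_i\to0$, then the rescaled spaces $(M_i,\ve_id_i)$ are precompact in the pointed Gromov--Hausdorff topology. Their Ricci tensors need not have a common lower bound.

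\begin{theorem}\label{T:P}
Suppose that $P$ has nonnegative coarse Ricci curvature and satisfies \emph{(H.4)}. There is $C=C(n,A)$ such that for every ball $B=B(x,r)$ and every $f\in C^1(M)$,
\begin{equation}\label{PI}
\int_B|f-f_B|^2\,d\mu\le Cr^2\int_B|\nabla f|^2\,d\mu ,
\end{equation}
where $f_B$ is the mean of $f$ on $B$.
\end{theorem}

The two canonical walks on a manifold are covered. We say that $M$ has \emph{bounded geometry} if its injectivity radius $\operatorname{inj}(M)$ is positive and the curvature tensor and each of its covariant derivatives are bounded. Let $\mathcal M_\rho f(x)$ be the mean of $f$ on $B(x,\rho)$ with respect to the volume.

\begin{theorem}\label{T:ex}
Let $M$ be complete, connected and of bounded geometry. Assume one of the following:
\begin{itemize}
\item[(a)] for one $t_0>0$, the operator $e^{t_0\Delta}$ does not increase Lipschitz constants;
\item[(b)] for one $0<\rho<\operatorname{inj}(M)$, the operator $\mathcal M_\rho$ does not increase Lipschitz constants.
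\end{itemize}
Then $M$ satisfies the volume doubling property, the Poincar\'e inequality and the parabolic Harnack inequality at all scales.
\end{theorem}

\begin{remark}\label{R:ex}
On any closed connected manifold $\Sigma$ one has $|\nabla e^{t\Delta}f|^2\le e^{t\Delta}|\nabla f|^2$ for all $f$ once $t$ is large. Indeed, for $t\ge1$ the left side is at most $Ce^{-2\lambda_1t}\|\nabla f\|_2^2$, and the right side is at least $c\|\nabla f\|_2^2$. This inequality passes to products. So (a) holds on $\Sigma\times M_0$ if $M_0$ has bounded geometry and $\Ric\ge0$, even when $\Sigma$ is hyperbolic.
\end{remark}

\begin{remark}
Some noncollapsing assumption is needed. Give $\R\times S^1$ the metric $dr^2+e^{2h(r)}d\vartheta^2$, where $h$ is smooth and concave, $h(r)=r$ for $r\le-1$, and $h$ is constant for $r\ge0$. Let $P$ be the average over $S^1$ followed by $e^\Delta$. On radial functions $\Delta=\partial_r^2+h'\partial_r$, and $h''\le0$, so $P$ has nonnegative coarse curvature. The sectional curvature is bounded, but doubling fails in the cusp.
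\end{remark}

We now describe the proof of Theorem \ref{T:main}, taking $\kappa=0$. Let $w$ be $1$-Lipschitz, and call a geodesic \emph{calibrated} if $w$ increases along it at unit speed. The drift $Pw-w$ is nonincreasing along such a geodesic. This is the Laplacian comparison of M\"unch and Wojciechowski \cite{MW}. In the classical theory the decrease of $\Delta w$ controls $\int|\nabla^2w|^2$, and hence the spreading of nearby geodesics, as in the work of Colding and Naber \cite{CN}. Here the Hessian cannot be controlled in this way, since neighbouring geodesics may approach and recede at a rate of order one.

Instead, we project the law of one step of the walk along the gradient lines of $Pw$. We show that the projected law changes at a rate bounded by the square root of the rate at which drift is lost. A suitable overlap of two projected laws is therefore almost conserved along a pair of calibrated geodesics. It follows that calibrated geodesics of length $L$ which lose a total amount $D$ of drift can compress volume by at most a factor $Ce^{C\sqrt{LD}}$. This is Theorem \ref{T:MC}, the main new ingredient.

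The rest is a bootstrap on the best constant $\Theta$ in the displacement bound $\E_x\,d(x,X_t)\le\sqrt{\Theta t}$. Baudoin, Bonnefont and Garofalo \cite{BBG} also derive doubling from a confinement estimate for a semigroup. They use a dimension term and a Harnack inequality, neither of which is available to us. We deduce from Theorem \ref{T:MC} that the doubling constant is at most $e^{C\sqrt\Theta}$. This step uses a distance-like function with a uniform bound on its drift, a device that appears on graphs in M\"unch's work \cite{Mu}. Conversely, an argument from \cite{BHM} bounds $\Theta$ by the logarithm of the doubling constant. Thus $\Theta\le C\sqrt\Theta$, and $\Theta$ is bounded.

The square root in Theorem \ref{T:MC} comes from the strict convexity of the Riemannian norm. For this reason our argument does not apply to graphs.

\section{A measure contraction inequality along calibrated geodesics}

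\subsection{Framework and preliminary results}

From now on \eqref{curv} holds with $0\le\kappa\le1$. The letters $c,C$, with or without numerical subscripts, denote positive constants depending only on $n$ and $A$. A letter in the subscript indicates a further dependence.

By (H.1) and \eqref{BG},
\begin{equation}\label{loc}
V(x,R)\le C(R/r)^ne^{CR}V(x,r),\qquad c\min(r,1)^n\le V(x,r)\le Ce^{Cr}
\end{equation}
for $0<r\le R$. In particular, a ball of radius $R$ can be partitioned into $C_{R,r}$ sets of diameter at most $r$. Convolving the bounds in (H.2), and using \eqref{loc}, gives
\begin{equation}\label{up}
p_j(x,y)+|\nabla_xp_j(x,y)|\le C_je^{-d(x,y)^2/C_j},\qquad p_j(x,y)\le (C_s)^je^{-s\,d(x,y)}
\end{equation}
for all $j\ge1$ and $s>0$. Applying (H.3) along a chain of balls of radius $1/(3A)$ centred on a geodesic gives
\begin{equation}\label{low}
p_j(x,y)\ge c^j\qquad\text{if }d(x,y)\le j/(3A).
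\end{equation}
Finally, \eqref{curv} implies
\begin{equation}\label{lip}
\Lip(P^jf)\le e^{j\kappa}\Lip(f).
\end{equation}

For the rest of this section we fix a $1$-Lipschitz function $w$. No constant will depend on it. Set
\[
u=e^{-\kappa}Pw,\qquad Z=\nabla u .
\]
Then $|Z|\le1$. For $1\le i\le3$ we have $\nabla^iPw(x)=\int\nabla_x^ip(x,y)(w(y)-w(x))\,d\mu(y)$. So $u$ is $C^3$, with $|\nabla^2u|+|\nabla^3u|\le C$. Since $|Pw-w|\le C$, there is $C_0$ such that
\begin{equation}\label{level}
|w(x)-w(x')|\le1\quad\Longrightarrow\quad|u(x)-u(x')|\le C_0 .
\end{equation}
For a unit vector $\xi\in T_xM$ and $j\ge1$ put
\begin{equation}\label{delta}
\delta_j(\xi)=e^{j\kappa}-\partial_\xi P^ju(x).
\end{equation}
By \eqref{lip}, $\delta_j\ge0$.

\subsection{Integration along gradient lines}

Let $\Phi_t$ be the flow of $Z$. Its Jacobian with respect to $\mu$ is $J_t(y)=\exp\int_0^t\dv Z(\Phi_sy)\,ds$, where $\dv$ is the divergence for $\mu$. We want to integrate densities along the orbits. These may stall in the closed set
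\[
\B=\{|Z|^2\le1/2\},
\]
so we introduce a damping there. Let $b$ be a fixed smooth function of $|Z|^2$, with values in $[0,1]$, equal to $1$ where $|Z|^2\le1/4$ and to $0$ outside $\B$. Let $C_1$ bound $|\nabla Z|$, $|\dv Z|$, $|\nabla\dv Z|$ and $|\nabla b|$. Put $\Lambda=2C_1+1$ and
\[
\theta_t(y)=\exp\Big(-\Lambda\Big|\int_0^tb(\Phi_sy)\,ds\Big|\Big).
\]
Gronwall's lemma gives
\begin{equation}\label{flow}
|D\Phi_t|,\quad J_t^{\pm1},\quad|\nabla\log J_t|,\quad\Lambda^{-1}|\nabla\log\theta_t|\ \le\ e^{C_1|t|}.
\end{equation}
We have $1\le b+4|Z|^2$, and $u$ increases along the flow at the rate $|Z|^2$. Therefore
\begin{equation}\label{damp}
e^{2C_1|t|}\theta_t(y)\le\exp\big(-|t|+4\Lambda|u(\Phi_ty)-u(y)|\big).
\end{equation}
If $y\notin\B$ and $|h|$ is small, then for all $t$,
\begin{equation}\label{cocycle}
\theta_t(\Phi_hy)=\theta_{t+h}(y),\qquad J_t(\Phi_hy)J_h(y)=J_{t+h}(y).
\end{equation}
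Define the projected laws by
\[
\sigma^j_x(y)=\int_\R p_j(x,\Phi_ty)\,J_t(y)\,\theta_t(y)\,dt,\qquad\sigma_x=\sigma^1_x .
\]

\begin{lemma}\label{L:sigma}
The following properties hold.
\begin{itemize}
\item[(i)] The function $\sigma_x^j(y)$ is $C^1$ in each variable. For $d(x,y)\le R$, it and its gradients in $x$ and $y$ are bounded by $C_{R,j}$.
\item[(ii)] If $y\notin\B$ and $|h|$ is small, then $\sigma^j_x(\Phi_hy)J_h(y)=\sigma^j_x(y)$.
\item[(iii)] We have $\sigma_x(y)\ge c$ if $d(x,y)\le1/(2A)$. Also $\sigma^j_x(y)\ge c^j$ if $d(x,y)+1\le j/(3A)$, and $\sigma^j_x(y)\le C^j$ if $d(x,y)\le1$.
\item[(iv)] Let $\rho>0$. If $d(x,\B)>4\rho$, $d(x,y)\ge4\rho$ and $|u(y)-u(x)|\le\rho$, then
\[
\sigma_x(y)\le C\exp\big(4\Lambda\rho-\rho^2/(2A)\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
With $z=\Phi_ty$ we have
\begin{equation}\label{uz}
|u(z)-u(y)|\le d(x,z)+|u(y)-u(x)|.
\end{equation}
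By \eqref{up}, \eqref{flow}, \eqref{damp} and the symmetry of $p_j$, the integrand and its two gradients are at most $C_{R,j}e^{-|t|}$ when $d(x,y)\le R$. This proves (i). Part (ii) follows from \eqref{cocycle}.

For the two lower bounds in (iii), restrict the integral to $|t|\le1/(2A)$ and to $|t|\le1$ respectively, and use (H.3) and \eqref{low}. For the upper bound use \eqref{damp}, \eqref{uz} and the second inequality in \eqref{up} with $s=4\Lambda$.

For (iv), we claim that the orbit of $y$ avoids $B(x,\rho)$. Suppose it contains a point $z$ of that ball. The arc from $z$ to $y$ has a subarc of length at least $3\rho$ in $\overline B(x,4\rho)$, where $|Z|>1/\sqrt2$. Since $u$ is monotone along the orbit, $|u(y)-u(z)|\ge3\rho/\sqrt2>2\rho$. This contradicts \eqref{uz}. Hence $d(x,z)\ge\rho$ for every $z=\Phi_ty$, and the integrand is at most
\[
A\exp\big(-|t|-d(x,z)^2/A+4\Lambda d(x,z)+4\Lambda\rho\big)\le C\exp\big(-|t|+4\Lambda\rho-\rho^2/(2A)\big).\qedhere
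\]
\end{proof}

The next lemma says that the projected law hardly changes when $x$ moves in a direction where $\delta_j$ is small.

\begin{lemma}\label{L:key}
Let $\xi\in T_xM$ be a unit vector, and let $h$ be a Lipschitz function supported in $\overline B(x,R)$. Then
\[
\Big|\int_Mh\,\partial_\xi\sigma^j_x\,d\mu\Big|\le C_{R,j}\big(\|h\|_\infty+\Lip(h)\big)\sqrt{\delta_j(\xi)} .
\]
\end{lemma}

\begin{proof}
We may assume $\|h\|_\infty+\Lip(h)\le1$. Let $\nu$ be the signed measure $\partial_\xi p_j(x,\cdot)\,\mu$, and let
\[
\phi(y)=\int_\R h(\Phi_ty)\,\theta_t(y)\,dt .
\]
By \eqref{flow} and \eqref{damp}, both $|\phi(y)|$ and the local Lipschitz constant of $\phi$ at $y$ are at most $H(y)=C_Re^{4\Lambda d(x,y)}$. Since $\theta_t(\Phi_{-t}z)=\theta_{-t}(z)$, the change of variables $z=\Phi_ty$ and Fubini's theorem give
\[
\int_Mh\,\partial_\xi\sigma^j_x\,d\mu=\int_M\phi\,d\nu .
\]

Let $\alpha$ be a unit speed minimizing geodesic from a point $y$ to a point $z$. We claim that
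\begin{equation}\label{along}
|(\phi\circ\alpha)'|\le4H(\alpha)\,|\dot\alpha-Z(\alpha)|\qquad\text{a.e.}
\end{equation}
If $\alpha_s\in\B$, this holds because $|\dot\alpha_s-Z|\ge1/4$. If $\alpha_s\notin\B$, then \eqref{cocycle} gives $\phi(\alpha_s)=\phi(\Phi_\ve\alpha_s)$ for small $\ve$, while $d(\alpha_{s+\ve},\Phi_\ve\alpha_s)=|\ve|\,|\dot\alpha_s-Z|+o(\ve)$. This proves \eqref{along}.

Since $|Z|\le1$, we have $|\dot\alpha-Z|^2\le2-2\langle\dot\alpha,Z\rangle$. Every point of $\alpha$ is within $d(x,y)+d(x,z)$ of $x$. So \eqref{along} and the Cauchy--Schwarz inequality give
\begin{equation}\label{pair}
|\phi(z)-\phi(y)|\le C_R\,e^{4\Lambda(d(x,y)+d(x,z))}\,d(y,z)^{1/2}\big(d(y,z)-u(z)+u(y)\big)^{1/2}.
\end{equation}

The measure $\nu$ has total mass zero. By \eqref{lip}, $\int f\,d\nu=\partial_\xi P^jf(x)\le e^{j\kappa}$ for every $1$-Lipschitz $f$. By Kantorovich duality there is a measure $\pi(dy,dz)$ with marginals $\nu^-$ and $\nu^+$ such that $\int d(y,z)\,d\pi\le e^{j\kappa}$. Consequently
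\[
\int\big(d(y,z)-u(z)+u(y)\big)\,d\pi\le\delta_j(\xi).
\]
By \eqref{up}, $\int e^{s\,d(x,\cdot)}d|\nu|\le C_{s,j}$ for every $s$. Integrating \eqref{pair} against $\pi$ and applying the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{An almost conserved quantity}

\begin{proposition}\label{P:K}
There are constants $c_0\in(0,1]$, $R_0\ge1$ and $q\in\mathbb N$, depending only on $n$ and $A$, and a Lipschitz function $K:M\times M\to[0,C]$ with the following properties.
\begin{itemize}
\item[(a)] $K(x,x')\ge c$ if $d(x,x')\le c_0$, and $K(x,x')=0$ if $d(x,x')\ge R_0$.
\item[(b)] For a unit vector $\xi\in T_xM$ put
\[
\eta(\xi)=\big(\delta_1(\xi)+\delta_q(\xi)+\one_{\{d(x,\B)\le R_0\}}\big)^{1/2}.
\]
If $\gamma,\gamma'$ are unit speed geodesics with $|w(\gamma_s)-w(\gamma'_s)|\le1$ for all $s$, then
\[
\Big|\frac d{ds}K(\gamma_s,\gamma'_s)\Big|\le C\big(\eta(\dot\gamma_s)+\eta(\dot\gamma'_s)\big)\qquad\text{for a.e. }s .
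\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a cutoff that is invariant under the flow.} Let $r\ge2$, $q=\lceil18Ar\rceil$ and $\tau_x=\sigma^q_x$. By Lemma \ref{L:sigma}(iii) and (iv) there is $C_2$, independent of $r$, such that
\[
\tau_x\ge e^{-C_2r}\ \text{ on }\overline B(x,5r),\qquad \sigma_x/\tau_x\ge e^{-C_2r}\ \text{ on }B(x,1/(2A)),
\]
and, if $d(x,\B)>5r$,
\[
\sigma_x/\tau_x\le e^{C_2r-r^2/(2A)}\quad\text{on }\ \mathcal A_x=\{4r\le d(x,\cdot)\le5r\}\cap\{|u-u(x)|\le1\}.
\]
Fix $r$ so large that $e^{C_2r-r^2/(2A)}\le\ve_0:=\frac12e^{-C_2r}$. Choose a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,\ve_0]$ and $\psi=1$ on $[2\ve_0,\infty)$. Then $\psi(\sigma_x/\tau_x)=1$ on $B(x,1/(2A))$, and
\begin{equation}\label{vanish}
\psi(\sigma_x/\tau_x)=\psi'(\sigma_x/\tau_x)=0\ \text{ on }\mathcal A_x\qquad\text{if }d(x,\B)>5r .
\end{equation}

\emph{Step 2: definition of $K$.} Choose a smooth $\zeta$ with $\one_{[-1/2,1/2]}\le\zeta\le\one_{[-1,1]}$, and write $\chi(s)=\min(1,s^+)$. Set
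\[
\omega_x=\zeta(u-u(x))\,|Z|^2\,\chi(5r-d(x,\cdot)),\qquad
k(x,x')=\int_M\psi\Big(\frac{\sigma_x}{\tau_x}\Big)\,\sigma_{x'}\,\omega_x\,d\mu .
\]
Put $c_0=1/(4A)$. If $d(x,\B)>5r$ and $d(x,x')\le c_0$, the integrand is at least $c$ on $B(x,c_0)$. So $k(x,x')\ge2\ve_1$ for a constant $\ve_1>0$.

Next, by \eqref{level} and Lemma \ref{L:sigma}(iv) applied at $x'$, there is a constant $\rho\ge C_0+1$ such that
\begin{equation}\label{far}
k(x,x')\le\ve_1\quad\text{if }\ d(x',\B)>4\rho,\ \ |w(x)-w(x')|\le1,\ \ d(x,x')\ge4\rho+5r .
\end{equation}
Let $R_0=4\rho+5r+2$ and
\[
K(x,x')=\chi\big(R_0-d(x,x')\big)\big(k(x,x')-\ve_1\big)^++\chi\big(5r+1-d(x,\B)\big)\,\chi\big(1-d(x,x')\big).
\]
By Lemma \ref{L:sigma}(i) and the lower bound on $\tau_x$, we have $K\le C$ and $\Lip(K)\le C$. The lower bound in (a) comes from the first term if $d(x,\B)>5r$, and from the second term otherwise. The rest of (a) is clear.

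\emph{Step 3: proof of} (b). Put $x=\gamma_s$, $x'=\gamma'_s$, $\xi=\dot\gamma_s$ and $\xi'=\dot\gamma'_s$. If $x$ or $x'$ is within $R_0$ of $\B$, the claim follows from $\Lip(K)\le C$. If $d(x,x')>R_0$, the derivative is zero. In the remaining case \eqref{far} shows that $K=(k-\ve_1)^+$ along the two geodesics for parameters near $s$. So it suffices to bound the derivative of $k$.

By \eqref{vanish}, for all $\tilde x$ near $x$,
\[
k(\tilde x,x')=\int_{B(x,9r/2)}\psi\Big(\frac{\sigma_{\tilde x}}{\tau_{\tilde x}}\Big)\,\sigma_{x'}\,\zeta(u-u(\tilde x))\,|Z|^2\,d\mu .
\]
This is a $C^1$ function of $(\tilde x,x')$. With $\psi$ and $\psi'$ evaluated at $\sigma_x/\tau_x$, its derivative in the direction $(\xi,\xi')$ is
\begin{multline*}
\int\psi\,\omega_x\,\partial_{\xi'}\sigma_{x'}\,d\mu
+\int\frac{\psi'\sigma_{x'}\omega_x}{\tau_x}\,\partial_\xi\sigma_x\,d\mu
-\int\frac{\psi'\sigma_x\sigma_{x'}\omega_x}{\tau_x^2}\,\partial_\xi\tau_x\,d\mu\\
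-\partial_\xi u(x)\int_{B(x,9r/2)}\psi\,\sigma_{x'}\,\zeta'(u-u(x))\,|Z|^2\,d\mu .
\end{multline*}
In each of the first three integrals, the coefficient of the derivative is supported in $\overline B(x,5r)$, and its supremum and Lipschitz constant are at most $C$. By Lemma \ref{L:key} these integrals are bounded by $C\sqrt{\delta_1(\xi')}$, $C\sqrt{\delta_1(\xi)}$ and $C\sqrt{\delta_q(\xi)}$.

The last integral is zero. Indeed, $B(x,5r)$ does not meet $\B$. By Lemma \ref{L:sigma}(ii), in this ball $\sigma_x/\tau_x$ is constant along the flow and $\dv(\sigma_{x'}Z)=0$. So the vector field $Y=\psi\,\sigma_{x'}Z$ is divergence free there, and the integrand equals $\dv\big(\zeta(u-u(x))Y\big)$. By \eqref{vanish} the field $\zeta(u-u(x))Y$ has compact support in $B(x,9r/2)$. This completes the proof.
\end{proof}

\subsection{The measure contraction inequality}

Let $m=\max\{q,\lceil3A(R_0+1)\rceil\}$. A unit speed geodesic $\gamma:[0,L]\to M$ is \emph{calibrated} if $w(\gamma_L)-w(\gamma_0)=L$. It is then minimizing, and $w(\gamma_s)=w(\gamma_0)+s$. Its \emph{defect} is
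\[
\df(\gamma)=\sum_{j=1}^m\int_0^L\delta_j(\dot\gamma_s)\,ds .
\]
In terms of the drifts $g_j=P^jw-w$, integrating \eqref{delta} gives
\begin{equation}\label{def}
\df(\gamma)=\sum_{j=1}^m\Big[(e^{j\kappa}-e^{-\kappa})L+e^{-\kappa}\big(g_{j+1}(\gamma_0)-g_{j+1}(\gamma_L)\big)\Big].
\end{equation}

\begin{lemma}\label{L:bad}
Every calibrated geodesic $\gamma$ of length $L$ satisfies
\[
L\int_0^L\eta(\dot\gamma_s)^2\,ds\le C+CL\,\df(\gamma).
\]
\end{lemma}

\begin{proof}
We only have to bound the time that $\gamma$ spends within $R_0$ of $\B$. Suppose $d(\gamma_s,y)\le R_0$ for some $y\in\B$. Since $|\nabla Z|\le C_1$, there is $c_1\le1$ such that $|Z|\le9/10$ on $B(y,2c_1)$. By \eqref{low}, $P^m(\gamma_s,B(y,c_1))\ge2c_2$ for some $c_2$. By \eqref{up} there is a constant $L_0$ such that $P^m(\gamma_{s'},B(y,2c_1))\le c_2$ whenever $s'\in[0,L]$ and $|s-s'|=L_0$.

Couple $Y\sim P^m(\gamma_s,\cdot)$ and $Y'\sim P^m(\gamma_{s'},\cdot)$ so that $\E\,d(Y,Y')\le e^{m\kappa}L_0$. With probability at least $c_2$ we have $Y\in B(y,c_1)$ and $Y'\notin B(y,2c_1)$. On this event $|u(Y)-u(Y')|\le d(Y,Y')-c_1/10$. Hence
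\[
|P^mu(\gamma_s)-P^mu(\gamma_{s'})|\le e^{m\kappa}L_0-c_1c_2/10 .
\]
So the integral of $\delta_m(\dot\gamma)$ over the interval between $s$ and $s'$ is at least $c_1c_2/10$.

If $L\ge2L_0$, such an $s'$ exists for every $s$. Fubini's theorem then bounds the time in question by $C\df(\gamma)$. If $L<2L_0$, the product of this time with $L$ is at most $4L_0^2$.
\end{proof}

We come to the central estimate of the paper. For $E\subset M$ let $E^{(1)}=\{d(\cdot,E)<1\}$.

\begin{theorem}\label{T:MC}
Let $E_0,E_1\subset M$ be Borel sets, and let $L>0$, $D\ge0$. Suppose that every point of $E_1$ is the endpoint of a calibrated geodesic that starts in $E_0$, has length $L$, and has defect at most $D$. Then
\[
\mu(E_1)\le Ce^{C\sqrt{LD}}\,\mu\big(E_0^{(1)}\big).
\]
\end{theorem}

\begin{proof}
Take a $1$-separated subset of $E_1$ with a finite number $I\ge1$ of points, and let $\gamma^1,\dots,\gamma^I$ be the corresponding geodesics. By \eqref{loc} it suffices to bound $I$ by the right side.

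The differences $w(\gamma^i_s)-w(\gamma^j_s)$ do not depend on $s$. Put $K_{ij}(s)=K(\gamma^i_s,\gamma^j_s)$ if this difference has modulus at most $1$, and $K_{ij}=0$ otherwise. For a given $s$, let
\[
n_i=\#\{j:d(\gamma^i_s,\gamma^j_s)\le c_0\}\ge1 .
\]
Write $i\sim j$ if $d(\gamma^i_s,\gamma^j_s)\le R_0$, and let $\bar n_i=\#\{j:j\sim i\}$. Since $w$ is $1$-Lipschitz, Proposition \ref{P:K}(a) gives $\sum_jK_{ij}^2\ge c\,n_i$. So
\[
F(s)=\frac1I\sum_i\log\sum_jK_{ij}(s)^2
\]
is a Lipschitz function on $[0,L]$.

The sum of $1/n_i$ over those $i$ for which $\gamma^i_s$ lies in a given set of diameter at most $c_0$ is at most $1$. By \eqref{loc}, it follows that
\begin{equation}\label{count}
\sum_{i:\,i\sim j}\frac1{n_i}\le C\ \text{ for each }j,\qquad\text{and hence}\qquad\sum_i\frac{\bar n_i}{n_i}\le CI .
\end{equation}
Likewise $E_0$ is covered by at most $C\mu(E_0^{(1)})$ sets of diameter at most $c_0$. So at $s=0$ we have $\sum_i1/n_i\le C\mu(E_0^{(1)})$, and Jensen's inequality gives
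\[
F(0)\ge\log I-\log\mu\big(E_0^{(1)}\big)-C .
\]
At $s=L$ the points are $1$-separated. So $\bar n_i\le C$, and $F(L)\le C$.

It remains to bound $F'$. Write $\eta_i=\eta(\dot\gamma^i_s)$. By Proposition \ref{P:K}, for almost every $s$ we have $|K'_{ij}|\le C(\eta_i+\eta_j)\one_{\{i\sim j\}}$. The Cauchy--Schwarz inequality in $j$ gives
\[
|F'|\le\frac2I\sum_i\Big(\frac{\sum_j|K'_{ij}|^2}{\sum_jK_{ij}^2}\Big)^{1/2}
\le\frac CI\sum_i\eta_i\Big(\frac{\bar n_i}{n_i}\Big)^{1/2}+\frac CI\sum_i\Big(\frac1{n_i}\sum_{j:\,j\sim i}\eta_j^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality in $i$ and \eqref{count}, each term on the right is at most $C\big(I^{-1}\sum_i\eta_i^2\big)^{1/2}$. Lemma \ref{L:bad} now yields
\[
F(0)-F(L)\le C\Big(\frac LI\sum_i\int_0^L\eta_i^2\,ds\Big)^{1/2}\le C+C\sqrt{LD}.
\]
Together with the bounds on $F(0)$ and $F(L)$, this proves the theorem.
\end{proof}

\section{Volume doubling property}

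In this section we prove Theorem \ref{T:main}. Let $\ell_t(x)=\E_x\,d(x,X_t)$. By (H.2) and the Markov property, $\ell_{t+1}\le\ell_t+C$. Fix an integer $T\ge1$ with $\kappa T\le1$, and let $\Theta$ be the smallest number in $[1,\infty)$ such that
\begin{equation}\label{Theta}
\ell_t(x)\le\sqrt{\Theta t}\qquad\text{for all }x\in M\text{ and all integers }0\le t\le T .
\end{equation}
This number is finite, since $\ell_t\le Ct$. We shall bound it independently of $T$.

\subsection{From displacement to doubling}

\begin{proposition}\label{P:A}
For every $o\in M$ and $0<r\le4\sqrt{\Theta T}$,
\[
V(o,2r)\le e^{C\sqrt\Theta}\,V(o,r).
\]
\end{proposition}

\begin{proof}
Since $(98/78)^4>2$, it suffices to prove
\begin{equation}\label{step}
V(o,98a)\le e^{C\sqrt\Theta}\,V(o,78a),\qquad0<a\le\sqrt{\Theta T}.
\end{equation}
For $a\le\sqrt\Theta$ this follows from \eqref{loc}. Otherwise $a\ge1$, and we put $t=\lfloor a^2/\Theta\rfloor$. Then $a^2/(2\Theta)\le t\le T$ and $\kappa\le\Theta/a^2$.

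\emph{Step 1: a distance-like function with small drift.} Let $f=d(o,\cdot)$ and $v=t^{-1}\sum_{k=0}^{t-1}P^kf$. By \eqref{Theta},
\[
|v-f|\le a,\qquad Pv-v=\frac{P^tf-f}t\le\frac{2\Theta}a .
\]
Define the $1$-Lipschitz function
\[
w(x)=\min_{y\in M}\big(2v(y)+d(y,x)\big).
\]
Taking $y=o$ gives $w\le f+2a$. On the other hand $2v(y)+d(y,x)\ge f(x)+f(y)-2a$. So $|w-f|\le2a$, and the minimum is attained at a point $y(x)\in\overline B(o,4a)$.

Write $y=y(x)$. Since $w$ is $1$-Lipschitz and $w\le2v$, we have $w(y)=2v(y)$, and every minimizing geodesic from $y$ to $x$ is calibrated. It follows that $Pw(y)-w(y)\le2(Pv-v)(y)\le4\Theta/a$. By \eqref{curv},
\[
Pw(x)-w(x)\le Pw(y)-w(y)+\kappa\,d(x,y)\le\frac{\Theta}{a^2}\big(8a+f(x)\big).
\]
Apply $P^i$ to this inequality, use $P^if\le f+Ci$, and sum over $i<j$. We obtain a number $\ve=C\Theta/a$ such that
\begin{equation}\label{drift}
g_j=P^jw-w\le\ve\quad\text{on }U=\{w\le100a\},\qquad1\le j\le m+1 .
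\end{equation}

\emph{Step 2: a lower bound for the drift on half of $U$.} By the symmetry of $p_j$,
\[
\int_Ug_j\,d\mu=\int_U\int_{M\setminus U}\big(w(y)-w(x)\big)\,p_j(x,y)\,d\mu(y)\,d\mu(x)\ge0 .
\]
So $G=\sum_{j=2}^{m+1}(\ve-g_j)$ is nonnegative on $U$, and its mean on $U$ is at most $m\ve$. Therefore the set $U'=U\cap\{G\le2m\ve\}$ has measure at least $\mu(U)/2$.

\emph{Step 3: contraction.} Let
\[
E_1=U'\cap\{w\ge50a\},\qquad E_0=\{w\le75a\},\qquad L=25a .
\]
If $x\in E_1$, then $d(x,y(x))\ge44a$. The last portion of length $L$ of a minimizing geodesic from $y(x)$ to $x$ is a calibrated geodesic $\gamma$ with $\gamma_0\in E_0\subset U$. By \eqref{def} and \eqref{drift},
\[
\df(\gamma)\le C\kappa L+G(x)\le C\Theta/a .
\]
Since $E_0^{(1)}\subset B(o,78a)$, Theorem \ref{T:MC} gives $\mu(E_1)\le e^{C\sqrt\Theta}V(o,78a)$. Finally, $U'\setminus E_1\subset B(o,78a)$ and $B(o,98a)\subset U$. This proves \eqref{step}.
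\end{proof}

\subsection{From doubling to displacement}

The following proposition is proved for graphs in \cite[Section 2]{BHM}. We adapt that proof.

\begin{proposition}\label{P:B}
Let $o\in M$, let $t\in[2,T]$ be an even integer, and put $\ell=\ell_t(o)$. Then
\[
e^{c\ell^2/t}\le4\,\frac{V(o,4\ell)}{V(o,\ell/8)} .
\]
\end{proposition}

\begin{proof}
By (H.2) and \eqref{loc}, the variable $d(x,X_1)$ is sub-Gaussian, uniformly in the starting point $x$. So $P(e^h)\le\exp(Ph+C\Lip(h)^2)$ for every Lipschitz function $h$. By \eqref{lip} and $\kappa T\le1$, iteration gives $P^k(e^h)\le\exp(P^kh+Ck\Lip(h)^2)$ for $k\le T$. Consequently, for $1$-Lipschitz $f$, $s>0$ and $1\le k\le T$,
\begin{equation}\label{conc}
\PP_x\big(f(X_k)-P^kf(x)\ge s\big)\le e^{-cs^2/k}.
\end{equation}

Let $f=d(o,\cdot)$, $B_1=B(o,\ell/8)$ and $B_2=B(o,4\ell)$. Since $\Lip(P^tf)\le3$, we have $5\ell/8\le P^tf\le11\ell/8$ on $B_1$. For $x\in B_1$, inequality \eqref{conc} applied to $-f$ gives $P^t(x,B_1)\le e^{-c\ell^2/t}$, and Markov's inequality gives $P^t(x,B_2)\ge1/2$. As $t$ is even, $P^t$ is positive semidefinite on $L^2(\mu)$. Hence
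\[
\tfrac14\mu(B_1)^2\le\langle P^t\one_{B_1},\one_{B_2}\rangle^2\le\langle P^t\one_{B_1},\one_{B_1}\rangle\langle P^t\one_{B_2},\one_{B_2}\rangle\le e^{-c\ell^2/t}\mu(B_1)\mu(B_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
In Proposition \ref{P:B} we have $\ell\le\sqrt{\Theta T}$. So five applications of Proposition \ref{P:A} bound the ratio of volumes there by $e^{C\sqrt\Theta}$. Thus
\[
\ell_t(o)^2\le C\sqrt\Theta\;t
\]
for all $o$ and all even $t\le T$. Since $\ell_{t+1}\le\ell_t+C$, the same holds for odd $t\le T$. The minimality of $\Theta$ gives $\Theta\le C\sqrt\Theta$. Hence $\Theta$ is bounded by a constant that depends only on $n$ and $A$. Together with \eqref{conc}, this proves the bound on $\E_x\,d(x,X_t)^2$.

If $\kappa=0$, then $T$ is arbitrary. Proposition \ref{P:A} gives $V(x,2r)\le CV(x,r)$ for all $x$ and $r$, and \eqref{main} follows by iteration.

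If $\kappa>0$, take $T=\lfloor1/\kappa\rfloor$ and put $r_0=\kappa^{-1/2}$. We obtain the doubling inequality for all $x$ and all $r\le2r_0$. For $R\ge r_0$, choose a maximal $r_0$-separated set $\{z_i\}$ in $B(x,R-r_0/2)$. The balls $B(z_i,r_0/2)$ are disjoint and lie in $B(x,R)$, and the balls $B(z_i,4r_0)$ cover $B(x,R+r_0)$. Hence $V(x,R+r_0)\le CV(x,R)$. Iterating these two inequalities proves \eqref{main}.
\end{proof}

\section{Poincar\'e inequality, Gaussian bounds and parabolic Harnack inequality}

In this section $\kappa=0$ and (H.4) holds. For $0<\lambda<1$ consider the Markov kernel
\[
G_\lambda=\lambda\sum_{k\ge1}(1-\lambda)^{k-1}P^k .
\]
Thus $G_\lambda(x,\cdot)$ is the law of $X_{\mathsf N}$, where $\mathsf N$ is an independent geometric time with mean $1/\lambda$. We first show, by doubling the variables, that these laws overlap for starting points at distance $c/\sqrt\lambda$.

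\begin{lemma}\label{L:TV}
For every Borel set $E$ and all $x,y\in M$,
\[
G_\lambda(x,E)-G_\lambda(y,E)\le\tfrac14+C\sqrt\lambda\,d(x,y).
\]
\end{lemma}

\begin{proof}
Let $a=G_\lambda\one_E$, let $j$ be as in (H.4), and put $\mathcal V=P^j(a^2)-(P^ja)^2$. We have $a-Pa=\lambda P(\one_E-a)$, and so $|a-P^ja|\le j\lambda$. Moreover
\[
\nabla Pa(y)=\int\nabla_yp(y,z)\big(a(z)-P^ja(y)\big)\,d\mu(z).
\]
So (H.2) and (H.4) give
\begin{equation}\label{grad}
|\nabla a|\le A\sqrt{\mathcal V}+C\lambda .
\end{equation}

Let $\varphi(s)=s-s^2/4$, which is $1$-Lipschitz on $[0,1]$. For $\alpha>0$ set
\[
\Psi(x,y)=a(x)-\varphi(a(y))-\alpha\,d(x,y),\qquad\Psi^*=\sup\Psi .
\]
Suppose that $\Psi^*>1/4$, and let $0<\ve<\Psi^*-1/4$. By Ekeland's variational principle there are $x,y$ such that
\[
\Psi(x,y)\ge\Psi^*-\ve,\qquad\Psi(x,y')\le\Psi(x,y)+\ve\,d(y,y')\quad\text{for all }y' .
\]
Since $\Psi\le1/4$ on the diagonal, $x\ne y$. Moving $y'$ from $y$ towards $x$ along a minimizing geodesic shows that $|\nabla a(y)|\ge\alpha-\ve$.

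Now integrate $\Psi\le\Psi^*$ against an optimal coupling of $P^j(x,\cdot)$ and $P^j(y,\cdot)$. By \eqref{lip},
\[
P^ja(x)-\varphi(P^ja(y))+\tfrac14\mathcal V(y)-\alpha\,d(x,y)\le\Psi^*.
\]
Hence $\mathcal V(y)\le4\ve+8j\lambda$. Inserting this in \eqref{grad} and letting $\ve\to0$, we find $\alpha\le C\sqrt\lambda$. So $\Psi^*\le1/4$ when $\alpha=2C\sqrt\lambda$. Since $\varphi(s)\le s$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:P}]
Let $B=B(o,r)$ with $r\ge1$. By Lemma \ref{L:TV} we can choose $\lambda=c/r^2$ so that $G_\lambda(x,\cdot)$ and $G_\lambda(y,\cdot)$ are at total variation distance at most $1/2$ for all $x,y\in B$.

Let $B^*=B(o,\beta r)$ with $\beta>1$, and let $\mathsf T$ be the exit time of the walk from $B^*$. For $x\in B$, Theorem \ref{T:main} and the strong Markov property give
\[
(\beta-1)r\,\PP_x(\mathsf T\le\mathsf N)\le\E_x\,d(x,X_{\mathsf N})+\E_x\big[d(X_{\mathsf T},X_{\mathsf N});\,\mathsf T\le\mathsf N\big]\le C\,\E\sqrt{\mathsf N}\le Cr .
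\]
Fix the constant $\beta$ so that $\PP_x(\mathsf T\le\mathsf N)\le1/8$.

Let $\widehat P$ be the walk on $B^*$ that stays in place instead of jumping out of $B^*$. It is reversible with respect to $\mu$. Define $\widehat G_\lambda$ from $\widehat P$ as above. The two walks agree before time $\mathsf T$. So for $x,y\in B$ the measures $\widehat G_\lambda(x,\cdot)$ and $\widehat G_\lambda(y,\cdot)$ have a common part of mass at least $1/4$. Hence
\[
|f(x)-f(y)|^2\le8\big(e(x)+e(y)\big),\qquad e(x)=\int|f(x)-f(z)|^2\,\widehat G_\lambda(x,dz).
\]
Since $1-s^k\le k(1-s)$ on $[-1,1]$, we have $I-\widehat G_\lambda\le\lambda^{-1}(I-\widehat P)$ as operators on $L^2(B^*,\mu)$. Integrating over $B\times B$, we obtain
\begin{equation}\label{disc}
\int_B|f-f_B|^2\,d\mu\le8\int_{B^*}e\,d\mu\le\frac8\lambda\iint_{B^*\times B^*}|f(x)-f(z)|^2\,p(x,z)\,d\mu(x)\,d\mu(z).
\end{equation}

We bound the double integral as in the segment inequality of \cite{CC}. For almost every pair $(x,z)$ there is a unique minimizing geodesic $\gamma_{xz}:[0,1]\to M$. It lies in $B^{**}=B(o,2\beta r)$, and
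\[
|f(x)-f(z)|^2\le d(x,z)^2\int_0^1|\nabla f|^2(\gamma_{xz}(s))\,ds .
\]
By symmetry it suffices to treat $s\ge1/2$. For fixed $x$ and $s$, the map $z\mapsto y=\gamma_{xz}(s)$ is injective off the cut locus of $x$. By (H.1) its Jacobian is at least $ce^{-Cd(x,z)}$. So by (H.2) the double integral in \eqref{disc} is at most
\[
C\int_{B^{**}}\int_Me^{-d(x,y)^2/C}\,|\nabla f(y)|^2\,d\mu(x)\,d\mu(y)\le C\int_{B^{**}}|\nabla f|^2\,d\mu .
\]

We have proved \eqref{PI} for $r\ge1$, with $B(o,2\beta r)$ in place of $B$ on the right. For $r\le1$ the same inequality follows from (H.1) and \cite{Bu}. On a complete manifold with a doubling measure, this weak form implies \eqref{PI} by Jerison's covering argument \cite{J}; see \cite[Section 5.3]{SCbook}.
\end{proof}

Since $\mu$ is comparable to $\vol$, doubling and the Poincar\'e inequality also hold for the Riemannian volume. Grigor'yan \cite{Gri} and Saloff-Coste \cite{SC} proved that these two properties together are equivalent to the parabolic Harnack inequality. They are also equivalent to two-sided Gaussian bounds, see \cite[Chapter 5]{SCbook}. This gives the following result.

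\begin{theorem}\label{T:H}
Under the assumptions of Theorem \ref{T:P}, the heat kernel $h_t$ of the Laplace--Beltrami operator satisfies, for all $t>0$ and $x,y\in M$,
\[
\frac c{V(x,\sqrt t)}\,e^{-Cd(x,y)^2/t}\le h_t(x,y)\le\frac C{V(x,\sqrt t)}\,e^{-cd(x,y)^2/t}.
\]
Moreover, every positive solution $v$ of the heat equation on $(0,4r^2)\times B(x,2r)$ satisfies
\[
\sup_{(r^2,2r^2)\times B(x,r)}v\ \le\ C\inf_{(3r^2,4r^2)\times B(x,r)}v .
\]
\end{theorem}

\section{Heat operators, ball averages and harmonic functions}

\begin{proof}[Proof of Theorem \ref{T:ex}]
We check (H.1)--(H.4) for a suitable $P$ and $A$. The conclusion then follows from Theorems \ref{T:main}, \ref{T:P} and \ref{T:H}.

In case (a) take $\mu=\vol$ and $P=e^{t_0\Delta}$. Hypothesis (H.1) is clear. Hypothesis (H.2) is the Gaussian estimate for the heat kernel and its derivatives under bounded geometry \cite{CLY}. Comparison with hyperbolic space \cite{CY} gives $h_t(x,y)\ge c_te^{-d(x,y)^2/(3t)}$. This implies (H.3), and it implies (H.4) for a large enough $j$.

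In case (b) put $v(x)=\vol B(x,\rho)$, $\mu=v\cdot\vol$ and $P=\mathcal M_\rho^5$. Since $\rho<\operatorname{inj}(M)$, the function $v$ is smooth and bounded below, with bounded derivatives. This gives (H.1). The kernel of $\mathcal M_\rho$ with respect to $\mu$ is the bounded symmetric function
\[
k(x,y)=\frac{\one_{\{d(x,y)<\rho\}}}{v(x)v(y)} .
\]
The operator $\mathcal M_\rho$ maps bounded functions to bounded Lipschitz functions. It also maps $C^i_b$ boundedly into $C^{i+1}_b$. To see this, use a local orthonormal frame to write
\[
\mathcal M_\rho f(x)=\int_{|\xi|<\rho}f(\exp_x\xi)\,a(x,\xi)\,d\xi
\]
with $a$ smooth. Because $\exp_x$ is a diffeomorphism on a ball of radius larger than $\rho$, a derivative of $f(\exp_x\xi)$ in $x$ is a smooth combination of its derivatives in $\xi$. These are removed by an integration by parts. The estimates are uniform by bounded geometry.

Hence $p(\cdot,y)=\mathcal M_\rho^4k(\cdot,y)$ is bounded in $C^3_b$ and vanishes outside $B(y,5\rho)$. This gives (H.2). Hypothesis (H.3) is immediate, and (H.4) follows from \eqref{low} because $p$ has finite range.
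\end{proof}

The Harnack inequality gives the Liouville theorem for positive harmonic functions. Colding and Minicozzi \cite{CM} proved that doubling and the Poincar\'e inequality imply that the harmonic functions with a given rate of polynomial growth form a finite dimensional space. Both results therefore hold under a curvature bound at a single scale.

\begin{corollary}
Under the assumptions of Theorem \ref{T:P} or of Theorem \ref{T:ex}, every positive harmonic function on $M$ is constant. For every $k\ge0$ and $o\in M$, the harmonic functions $f$ with $|f|=O(1+d(o,\cdot)^k)$ form a finite dimensional space.
\end{corollary}

\end{document}
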